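\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\def\P{\mathbb P}\def\E{\mathbb E}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\R{\mathbb R}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\cK{\mathcal K}\def\cO{\mathcal O}\def\cD{\mathcal D}\def\cX{\mathcal X}
\newcommand{\iid}{i.i.d.}

\title{Finitary codings can fail without a phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Phase coexistence prevents a Gibbs measure on $\Z^d$ from being a finitary factor of an \iid\ process, and it has been asked whether, for models with finite energy, there is any other obstruction. We show that there is one, and that it is stable under perturbation. We construct a non-empty open set of nearest-neighbor interactions on $\Z^2$, with finitely many spin values and no hard constraints, on which the Gibbs measure is unique, depends analytically on the interaction, and is a factor of an \iid\ process, but not a finitary one. On a second open set with the same uniqueness and analyticity, the Gibbs measure is not a factor of an \iid\ process at all. The proofs rest on an exact renormalization map, which is made contracting by secret sharing.
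\end{abstract}

\section{Introduction}

A random field on $\Z^d$ is a \emph{factor of an \iid\ process} if it is the image of such a process under a measurable, translation-equivariant map. It is a \emph{finitary} factor, or \emph{ffiid}, if the map can be chosen so that each output value is almost surely determined by finitely many input values.

Van den Berg and Steif~\cite{BS} proved that the plus state of the Ising model is ffiid exactly when the Gibbs measure is unique. They also proved that, in the absence of hard constraints, coexistence of two translation-invariant Gibbs measures always rules out a finitary coding. The reason, which goes back to Marton and Shields~\cite{MS}, is that ffiid fields obey volume-order large deviation bounds; see also \cite{BMR,Steif}. Conversely, a unique Gibbs measure is known to be ffiid when the model is monotone~\cite{BS,HS} or satisfies exponential weak spatial mixing~\cite{Spinka}. Ray and Spinka~\cite{RS} showed, for several models with coexistence, that a finitary coding reappears once the choice of phase is discarded by passing to a gradient.

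These results suggest that a phase transition is the only obstruction. Ray and Spinka \cite[Section~6.2]{RS} single out the underlying problem: \emph{if a nearest-neighbor model with finite energy has a unique Gibbs measure, is this measure ffiid? Is it at least a factor of an \iid\ process?} The second question is due to van den Berg and Steif \cite[Question~3]{BS}. We answer both in the negative, and we show that the first has a negative answer even for measures which are factors of \iid\ processes.

A \emph{nearest-neighbor interaction} with finite spin set $S$ is a pair $\Phi=(\Phi_1,\Phi_2)$ of functions $S^2\to\R$. It gives $\sigma\in S^{\Z^2}$ the formal weight $\exp\sum_{v,i}\Phi_i(\sigma_v,\sigma_{v+e_i})$. All values are finite, so every such model has finite energy. We say that an open set $\cO\subset\R^{2|S|^2}$ of interactions is \emph{free of phase transitions} if
\begin{itemize}
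\item every $\Phi\in\cO$ has exactly one Gibbs measure $\mu_\Phi$, translation-invariant or not, and
\item the pressure, and $\mu_\Phi(g)$ for every local function $g$, are real-analytic functions of $\Phi\in\cO$.
\end{itemize}

\begin{thm}\label{thm:A}
For some finite $S$ there is a non-empty open set $\cO$, free of phase transitions, such that for every $\Phi\in\cO$ the measure $\mu_\Phi$ is a factor of an \iid\ process but is not ffiid.
\end{thm}

\begin{thm}\label{thm:B}
For some finite $S$ there is a non-empty open set $\cO$, free of phase transitions, such that for every $\Phi\in\cO$ the measure $\mu_\Phi$ is not a factor of an \iid\ process.
\end{thm}

The \iid\ processes here may take values in arbitrary spaces. A unique Gibbs measure obeys volume-order large deviation bounds \cite[Chapter~15]{Georgii}, so the classical test does not detect the obstruction in Theorem~\ref{thm:A}. Since the sets are open, the questions cannot be rescued by discarding critical or non-generic interactions. By~\cite{Spinka}, exponential weak spatial mixing fails throughout both sets.

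Examples of both kinds (without the openness) exist in every dimension $d\ge2$. Indeed, a stack of non-interacting planar layers has the product measure as its only Gibbs measure, and it is a (finitary) factor of an \iid\ process if and only if one layer is.

The closest earlier example that we know of is Hoffman's Markov random field which is K but not Bernoulli~\cite{Hoffman}; it relies on hard constraints. Austin~\cite{Austin} has recently related Bernoullicity of unique equilibrium measures to differentiability properties of the pressure. The analyticity above concerns only finite-dimensional families of interactions. Error correction has been used to build unusual finite-energy models in \cite{Gacs,MT}. There the protected information is visible locally and produces many Gibbs measures. Our task is to protect information on all scales while keeping the Gibbs measure unique.

\subsection{Outline of proof}

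We define gases of labeled particles, one for each large $n$, on rapidly growing scales $r_n$. In a typical configuration of level $n$, the positions are essentially independent and the labels encode a configuration of level $n+1$. No grid enters the definition, so there is no choice of origin for a boundary condition to select. The encoding has three features.

It is \emph{redundant}: each piece of data is repeated over a large rectangle, so that errors at one level rarely reach the next. It is \emph{secret}: a small window reveals the positions of nearby particles of the next level, but nothing about their labels. Thus, to first order, a perturbation depending on labels renormalizes to one depending only on positions, and the latter renormalizes to a constant. Every small perturbation therefore dies out, which gives uniqueness and analyticity.

Finally, it is \emph{spread out}. In the \emph{dense} version, encodings of two different labels differ almost everywhere. This contradicts concentration of measure and yields Theorem~\ref{thm:B}. In the \emph{sparse} version, two encodings differ only on a small set, which makes the measure a factor of an \iid\ process. However, encodings of \emph{many} different labels agree simultaneously almost nowhere. A finitary coding must fix most spins on the basis of local information, and it would thereby almost fix the particles at arbitrarily high levels. Distant regions cannot do this consistently, and Theorem~\ref{thm:A} follows.

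Several ingredients are borrowed. Hierarchical self-simulation is due to G\'acs~\cite{Gacs}. We use it in the fixed-point form of Durand, Romashchenko and Shen~\cite{DRS}, who also use growing zoom factors and error-correcting codes to spread differences across scales. The secret encoding combines Shamir's scheme~\cite{Shamir}, circuits on additive shares as in Ishai, Sahai and Wagner~\cite{ISW}, and Chaum's parity protocol~\cite{Chaum}. That local indistinguishability yields stability is familiar from topological order~\cite{BHM}. Computing a renormalized interaction by a cluster expansion of the constrained system is classical; see~\cite{EFS}.

\subsection{Coding definitions and notation}

Distances are in the supremum norm, and $B(v,t)=\{u\in\Z^2:|u-v|\le t\}$. A factor $\varphi(Y)$ of an \iid\ process $Y$ is finitary if there is an almost surely finite stopping time $R$, for the filtration generated by $(Y|_{B(0,t)})_{t\ge0}$, such that $Y|_{B(0,R)}$ determines $\varphi(Y)_0$. The $\bar d$-distance between two finite-valued invariant fields is the least probability of disagreement at the origin over invariant couplings. From Ornstein theory we use one fact: a $\bar d$-limit of factors of \iid\ processes on $\Z^2$ is a factor of an \iid\ process~\cite{OW}.

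\paragraph{Organization.}
Section~\ref{sec:model} defines the particle systems and Section~\ref{sec:decode} explains how one level is read from the level below. Section~\ref{sec:RG} proves a general renormalization result. Section~\ref{sec:nn} deduces uniqueness and analyticity for a nearest-neighbor model, and Section~\ref{sec:coding} proves the coding statements. Section~\ref{sec:open} lists open questions.

\section{A hierarchy of particle systems}\label{sec:model}

All statements about level $n$ are for $n\ge n_0$, where $n_0$ is a large constant. Put
\[ r_n=2^{n^4},\qquad b_n=n^{32},\qquad \beta_n=n^{33}, \]
and let $\lambda_n$ be the power of two with $n^5\le\lambda_nr_n^2<2n^5$. When $n$ is fixed we write $r=r_n$, $r'=r_{n+1}$, $L=r'/r$, and
\[ m=n^{12},\qquad J=n^{25},\qquad q=2^{3n^2},\qquad \tau=2^{\lceil n^{5/2}\rceil},\qquad T=2^{n^3}. \]
Note that $2^{4n^3}\le L\le e^{O(n^3)}$. In the \emph{sparse version} of the construction we set $\theta=2^{-n}$, and in the \emph{dense version} $\theta=1$. The difference plays no role before Section~\ref{sec:coding}.

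An \emph{$n$-configuration} $x$ is a set $P(x)\subset\Z^2$ of particles, each with a label in $\{0,1\}^{b_n}$. It is \emph{uncrowded} if every $r\times r$ square contains at most $4n^6$ particles. The \emph{host} of a site $v$ is the closest particle in $B(v,r)$, if there is one, with ties broken lexicographically. We shall define a translation-invariant formal weight
\begin{equation}\label{eq:W}
W_n(x)=\prod_{p\in P(x)}\lambda_n\,w_n(x,p),\qquad w_n(x,p)\in\{1,2^{-1},\dots,2^{-\beta_n}\},
\end{equation}
where $w_n(x,p)$ depends only on $x|_{B(p,3r)}$. The definition refers to the description of a one-tape Turing machine $\cM$, which is chosen in Section~\ref{sec:fixed}. For the finitely many $n$ at which the objects below do not fit, set $w_n\equiv1$.

\subsection{The circuit of a particle}

Let $x'$ be an uncrowded $(n+1)$-configuration, let $P'=P(x')$, and let $z\in P'$ have label $(\ell_i)_{i<b_{n+1}}$. The \emph{input} at $z$ consists of $n$ in unary, the list of relative positions and labels of the particles in $B(z,3r')$ (ordered by position and padded to a fixed length), $\beta_{n+1}$ bits called \emph{coins}, and \emph{coefficients} $c_0,\dots,c_{m-1}\in\F_q$. Put
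\[ f_z(t)=\sum_{i<m}c_it^i+\sum_{i<b_{n+1}}\ell_it^{m+i}\in\F_q[t]. \]
Identify $\F_q$ with $\{0,1\}^{3n^2}$, and let $\Sigma$ be the set of the first $\theta q$ strings. Let $\pi(t)=t$ for $t\in\Sigma$ and $\pi(t)=0$ otherwise. The \emph{intended output} consists of
\begin{itemize}
\item an acceptance bit, equal to $1$ if and only if the first $-\log_2w_{n+1}(x',z)$ coins vanish;
\item the $q^3$ \emph{symbols} $\pi(t_1f_z(t_0)+t_2)$, indexed by $(t_0,t_1,t_2)\in\F_q^3$.
\end{itemize}

Consider the usual tableau circuit of NAND gates which simulates $\tau$ steps of $\cM$ on this input \cite[Section~9.3]{Sipser}. The \emph{secret bits} of $z$ are the bits of its label, coins and coefficients, and one variable for each gate, input gates included. The \emph{equations} of $z$, over $\F_2$, say the following. Each input gate equals the appropriate constant, secret bit of $z$, or label bit of a particle in $B(z,3r')$. Each other gate equals the NAND of its predecessors. The acceptance bit equals~$1$. Finally, each bit of each symbol, regarded as a further variable, equals the corresponding output gate.

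The equations depend only on the relative positions of $P'\cap B(z,3r')$. Their number $E$ and the number $G$ of secret bits depend only on $n$, and both are $O(\tau^2)$.

We write every secret bit as a sum of $m$ bits, its \emph{shares}. Each equation then takes the form $u_1+\dots+u_J=0$, where each $u_i$ is a constant, a share, a product of two shares, or a bit of a symbol (we pad with zeros). For each equation we introduce \emph{flow bits} $\phi_{ij}=\phi_{ji}$, $1\le i<j\le J$, and replace the equation by the $J$ \emph{checks}
\begin{equation}\label{eq:check}
u_i=\sum_{j\ne i}\phi_{ij},\qquad 1\le i\le J.
\end{equation}
The checks have $2^{\binom{J-1}2}$ solutions $\phi$ if the equation holds, and none otherwise. Each check involves at most $J+1$ bits.

\subsection{Registers and records}

The data of $z$ is kept in \emph{registers}, each of which has a rectangular \emph{domain}. Let $H$ be the least power of two exceeding $q^3(mG+J^2E)$. The registers of $z$ are:
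\begin{itemize}
\item a \emph{presence register}, with value ``present'' and domain $B(z,7r')$;
\item a \emph{symbol register} for each symbol. Their domains are $q^3$ horizontal strips of equal height which partition $z+[-4r',4r']\times[-r',r')$;
\item a \emph{bit register} for each share and each flow bit. The domain of the $i$-th one is the horizontal strip $z+[-4r',4r']\times[ir'/H,(i+1)r'/H)$;
\item a \emph{check register}, with values in $\{0,1\}^{J+1}$, for each check. The domain of the $i$-th one is the vertical strip $z+[ir'/H,(i+1)r'/H)\times[-4r',4r']$.
\end{itemize}
All domains have sides at least $r'/H$, and $H=2^{o(n^3)}$. If $|z-z'|\le3r'$, then every vertical strip of $z$ fully crosses every horizontal strip of $z'$.

A \emph{state} $y$ consists of a set $P'$, uncrowded at level $n+1$, and values for all registers of its points. All registers of sites outside $P'$ are given the value ``absent''. Write $s_z$ for the shares of the label of $z$, and $a_z$ for the values of its other registers. Summing the shares $s_z$ gives an $(n+1)$-configuration $x'$, and we say that $y$ lies \emph{over} $x'$. A point $z\in P'$ is \emph{solved} if each of its check registers holds the values of the bits involved in that check, followed by zeros, and these values satisfy the check.

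The \emph{record} of $y$ at a site $p$ lists the vectors $z-p$, $z\in P'\cap B(p,7r')$, with the values of the registers whose domains contain $p$. There are $O(n^6)$ such registers, so a record takes $O(n^{31})$ bits. Fix a natural injective encoding of records as labels in $\{0,1\}^{b_n}$. The remaining labels are \emph{ill-formed}, and are read as listing nobody. In this way, a particle of an arbitrary $n$-configuration \emph{holds} a value for every register whose domain contains it.

If $p$ lies in a vertical strip of $z$, then a record at $p$ lists all points in $B(z,3r')$, and so determines the check belonging to that strip. A label at $p$ is \emph{valid} if it is well-formed and every check register in it is correctly padded, satisfies its check, and matches the bit and symbol registers in the same label to which that check refers. By the crossing property, $z$ is solved if and only if these conditions on its check registers hold at one site (equivalently, at all sites) of each crossing.

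\subsection{The weights}\label{sec:fixed}

Put
\[ K_1=\beta_{n+1}+m\log_2q+(m-1)(G-b_{n+1})+E\tbinom{J-1}2,\qquad K_2=(m-1)b_{n+1}, \]
and define the positive integer $K=2^{o(n^3)}$ by
\begin{equation}\label{eq:K}
2^{K_1+K_2-K}=\lambda_{n+1}.
\end{equation}
The \emph{tolls} of $z$ are located at the $K$ sites $z+(0,10ri)$, $1\le i\le K$, which lie in $B(z,r')$. They will make each point of $P'$ cost a factor $2^{-K}$.

A particle $p$ of an $n$-configuration is \emph{happy} if
\begin{enumerate}[(H1)]
\item its label is valid;
\item every particle $p'$ within distance $3r$ holds the same value as $p$ for every register whose domain contains both;
\item every site within distance $2r$ of $p$ has a host.
\end{enumerate}
A happy particle \emph{pays} a toll of $z$ if it lists $z$ and is the host of the location of that toll. Define
\[ w_n(x,p)=\begin{cases}2^{-\#\{\text{tolls paid by }p\}}&\text{if $p$ is happy},\\ 2^{-\beta_n}&\text{otherwise.}\end{cases} \]
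A particle pays $O(n^6)$ tolls, so $w_n$ has the form promised in \eqref{eq:W}.

\begin{lemma}\label{lem:fixed}
There is a machine $\cM$ which, for all large $n$, produces the intended output within $\tau$ steps, where $w_{n+1}$ is the weight defined from $\cM$ itself.
\end{lemma}
\begin{proof}
The definition of $w_n$ uses only the description of $\cM$, and never runs $\cM$. Given this description, $w_n(x,p)$ can be computed from the list of particles in $B(p,3r)$, for uncrowded $x$, in time polynomial in $n$. Indeed, the list has polynomial length. Locating strips and tolls is arithmetic on integers with $O(n^4)$ bits, and (H3) asks whether polynomially many squares cover a given square. The tableau is a periodic array of copies of one finite circuit, so a check can be computed from its index and the listed positions without writing down the other checks.

Hence there is a single algorithm which takes a description of $\cM$ and an input, and computes the intended output. For each fixed $\cM$ its running time is $2^{O(n^2)}$, the main cost being the $q^3$ symbols. The construction in Kleene's recursion theorem \cite[Section~6.1]{Sipser} gives a machine $\cM$ which writes down its own description and then runs this algorithm, with polynomial overhead. Finally, $2^{O(n^2)}\le\tau$ for large $n$.
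\end{proof}

We fix this machine from now on.

\begin{lemma}\label{lem:secret}
Let $x'$ be an uncrowded $(n+1)$-configuration.
\begin{enumerate}[(i)]
\item Over $x'$, each $s_z$ has $2^{K_2}$ possible values. For every choice of $(s_z)_{z\in P'}$, exactly $2^{K_1}w_{n+1}(x',z)$ values of $a_z$ solve $z$.
\item Choose the $s_z$ independently and uniformly, and then the $a_z$ independently and uniformly among the solutions. The joint law of any $m/3$ or fewer registers depends on $x'$ only through $P'$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $2^{\beta_{n+1}}w_{n+1}(x',z)$ accepted choices of coins and $q^m$ choices of coefficients. These determine the gates and the symbols. It remains to choose the shares and the flows, which determine the check registers. This gives (i).

For (ii), a flow bit $\phi_{ij}$ can be read from the register of check $i$, so we may assume that only shares, symbols and check registers are observed. Together they involve fewer than $m$ shares and fewer than $m$ symbols. Given all secret bits, these shares are independent and uniform. The symbols are functions of fewer than $m$ values of the polynomials $f_z$, and these values are independent and uniform because the coefficients are.

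Now condition on all shares and symbols, and let $I\subsetneq\{1,\dots,J\}$ index the observed checks of one equation. Every assignment of the flow bits incident to $I$ which satisfies these checks has the same number of extensions to a solution of \eqref{eq:check}. So the law of these flow bits depends only on $(u_i)_{i\in I}$, which is a function of the shares and symbols just considered.
\end{proof}

\section{Decoding}\label{sec:decode}

We associate a state $y=y(x)$ to every $n$-configuration $x$. Put $z\in P'$ if all but a fraction $n^{-7}$ of the sites in $B(z,r')$ have a host which lists $z$. The set $P'$ is uncrowded. Otherwise $4(n+1)^6+1$ of its points would lie in one $r'\times r'$ square, and by a union bound the host of some site of this square would list them all, which no record does. Each other register of $z\in P'$ is decided by a plurality vote among the sites whose host lies in its domain and lists $z$. Each site votes for the value held by its host, and ties and empty votes are settled by a fixed rule. Let $D(x)$ be the configuration $x'$ over which $y(x)$ lies. The map $D$ is local and commutes with all translations.

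For the analysis only, we partition $\Z^2$ into the squares $rv+[0,r)^2$, called \emph{$n$-cells}. With $n$ fixed, we call $n$-cells \emph{cells} and $(n+1)$-cells \emph{blocks}. Squares which touch at a side or a corner are adjacent. We say that
\begin{itemize}
\item a cell is \emph{regular} if it contains between $1$ and $n^6$ particles;
\item a particle is \emph{right} if its label is valid and is the record of $y(x)$ at its position;
\item a cell is \emph{bad} if it is not regular or contains a particle which is not right;
\item a cell is a \emph{fault} if it is not regular or contains an unhappy particle;
\item a site $z$ is \emph{safe} if fewer than $T$ faults meet $B(z,20r')$.
\end{itemize}
A particle at distance more than $3r$ from all bad cells is happy, so every fault is within $3r$ of a bad cell. Also, $z\in P'$ is solved if no bad cell meets $B(z,7r')$.

For a domain $R$, let $R^\circ=\{v:B(v,r)\subset R\}$. Every site of $R$ is within distance $r$ of $R^\circ$. Conditions (H2) and (H3) give the following \emph{propagation rule}: if $B(v,r)$ contains a happy particle $p$ and $|v-v'|\le1$, then $B(v',r)$ contains a particle; if moreover $v,v'\in R^\circ$, then all particles in $B(v',r)$ hold the same value as $p$ for the register of $R$.

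\begin{lemma}\label{lem:safe}
Let $z$ be safe.
\begin{enumerate}[(i)]
\item If $v\in B(z,4r')$, and the row of $v$ is at distance more than $3r$ from all unhappy particles in $B(z,20r')$, then $v$ has a host, which is happy and right.
\item If a domain of $z$ contains no unhappy particle, then all its particles hold the value given by $y(x)$.
\item If $z\in P'$, then $z$ is solved, and the number of its unpaid tolls is at most the number of unhappy particles in $B(z,20r')$.
\end{enumerate}
Consequently, every bad cell is within distance $20r'$ of a fault.
\end{lemma}
\begin{proof}
Call a row or column of $B(z,19r')$ \emph{calm} if it is at distance more than $r$ from all unhappy particles in $B(z,20r')$. At most $3rT$ rows and $3rT$ columns are not calm. This is a fraction at most $2^{-n^3}$ of any side of any domain. By propagation, either all sites of a calm line have hosts or none do. The second case would give more than $T$ empty cells, so the first holds.

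Consider a register of a site $z'\in B(z,12r')$, with domain $R$. Calm rows meet calm columns. So by propagation, all particles within distance $r$ of the calm lines of $R^\circ$ hold one common value. For the presence register, this value decides the vote on whether $z'\in P'$. For any other register it is ``absent'' exactly when the presence value is, and otherwise it wins the plurality vote. Thus the common value is the one given by $y(x)$. This proves (ii), since in that case propagation applies to all of $R^\circ$.

In (i), the host $p$ exists and is happy. If $p$ lies in a domain $R$, then it is within distance $r$ of some $v'\in R^\circ$, and the row of $v'$ is calm. Hence $p$ is right.

For (iii), each crossing of a vertical strip of $z$ with a horizontal strip to which it refers contains a right particle, by (i). So $z$ is solved. The tolls lie in rows $10r$ apart, so each unhappy particle prevents (i) from applying to at most one of them. The last assertion is (i) with $z=v$ the position of a particle.
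\end{proof}

The next lemma bounds the number of ways to label a configuration.

\begin{lemma}\label{lem:determine}
A configuration $x$ is determined by $y(x)$, the set $P(x)$, the set of unhappy particles with their labels, and the labels of the hosts of those points of $\frac{r'}{2H}\Z^2$ which are within distance $7r'$ of an unsafe site.
\end{lemma}
\begin{proof}
The data determine the faults and the safe sites. It suffices to find the value which a happy particle $p$ holds for a register of a site $z$, with domain $R\ni p$. If $R$ contains an unhappy particle, walk in $R^\circ$ from a site within distance $r$ of $p$, until the $r$-ball first contains an unhappy particle. By propagation, that particle holds the same value as $p$. Otherwise all particles in $R$ hold the same value. It is given by $y(x)$ if $z$ is safe. If $z$ is unsafe, it is held by the host of a point of $\frac{r'}{2H}\Z^2$ in $R^\circ$.
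\end{proof}

We also need to repair a configuration locally without causing damage elsewhere. For a union of blocks $C$, let $C^j$ be the set of sites within distance $jr'$ of $C$.

\begin{lemma}\label{lem:repair}
Any $x$ can be changed inside $C^{130}$ so that no cell in $C^{100}$ is bad, no new bad cell appears, and all bad cells outside $C^{130}$ remain bad. If $x$ is uncrowded, it remains so.
\end{lemma}
\begin{proof}
Obtain $\tilde y$ from $y(x)$ by deleting all points in $C^{120}$, and choosing a new $a_z$ which solves $z$ for each remaining $z\in C^{123}$. This is possible by Lemma~\ref{lem:secret}(i). Make the same deletions and substitutions in every well-formed label which lists these points. In $C^{102}$, give every particle the empty record, and remove particles until each cell has at most $n^6$. Then add a particle with the empty record to each empty cell of $C^{101}$. This causes no crowding, as an $r\times r$ square meets at most four cells.

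No site of $C^{120}$ is now listed. For all other sites, the presence votes and the sets of voters are unchanged. So the new configuration decodes to $\tilde y$, except possibly at registers which have no voters, and the domains of those contained no right particle. A particle which was right and was kept now carries the record of $\tilde y$. This record is valid, because the points in $C^{123}$ are solved and the checks of all other points are unaffected. Outside $C^{130}$, neither the particles nor the records have changed.
\end{proof}

\section{A general renormalization result}\label{sec:RG}

Fix a polydisc $\cD$ centered at $0$, with coordinates $\zeta=(\zeta_0,\dots,\zeta_k)$, and let $\zeta^\circ=(0,\zeta_1,\dots,\zeta_k)$. The coordinate $\zeta_0$ will be used to insert an observable. An \emph{$n$-perturbation} is a family $U=(U_X)$, indexed by finite connected unions of cells. Here $U_X(x;\zeta)$ depends on $x$ only through $x|_X$, is holomorphic in $\zeta$, is real for real $\zeta$, and does not depend on $\zeta_0$ unless $0\in X$. Put
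\[ \|U\|=\sup_{c}\sum_{X\supset c}e^{|X|}\|U_X\|_\infty,\qquad \Delta U(x;\zeta)=\sum_{X\ni0}\big(U_X(x;\zeta)-U_X(x;\zeta^\circ)\big), \]
where $c$ ranges over cells, $|X|$ counts cells, and $\|\cdot\|_\infty$ is a supremum over both $x$ and $\zeta$. We call $U$ \emph{small} if it is a sum of two perturbations $U^{\rm p}+U^{\ell}$, where $U^{\rm p}$ depends on $x$ only through the positions $P(x)$, and
\[ \|U^{\rm p}\|\le e^{-2n^4},\qquad \|U^{\ell}\|\le e^{-3n^4}. \]
For real $\zeta$, a random configuration is \emph{Gibbs for $U(\zeta)$} if it satisfies the DLR equations for the weight $W_n\exp\sum_XU_X(\cdot\,;\zeta)$. For $n>n_0$ the configuration space consists of the uncrowded configurations. \emph{For $n=n_0$ all configurations are allowed}, so that this level has no hard constraints.

\begin{prop}\label{prop:RG}
For every small $n$-perturbation $U$ there are a small $(n+1)$-perturbation $U'$ and a holomorphic function $h$ on $\cD$, with $|h|\le4e^{-n^4}$, such that the following holds. If $\zeta\in\cD$ is real and $x$ is Gibbs for $U(\zeta^\circ)$, then $x'=D(x)$ is Gibbs for $U'(\zeta^\circ)$, and
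\[ \E\, e^{\Delta U(x;\zeta)}=e^{h(\zeta)}\,\E\, e^{\Delta U'(x';\zeta)}. \]
\end{prop}

Neither $U'$ nor $h$ depends on the choice of the Gibbs measure. This is what will give uniqueness.

\subsection{A polymer representation}

Add the constant $2\|U_X\|_\infty$ to each $U^{\rm p}_X$. This changes neither the Gibbs measures nor $\Delta U$. Now $\|U\|=O(e^{-2n^4})$, and for real parameters each $U_X$ is either strictly positive or identically zero. Let $x$ be Gibbs for $U(\zeta^\circ)$. Given $x$, \emph{mark} each set $X$ independently with probability $1-e^{-U_X(x)}$. The joint formal weight of $x$ and the marks is
\begin{equation}\label{eq:joint}
W_n(x)\prod_{X\text{ marked}}(e^{U_X(x)}-1).
\end{equation}
Let $\eta$ be the set of blocks within distance $100r'$ of a bad cell or a marked set. A \emph{polymer} is a finite connected union of blocks $\gamma$, and $|\gamma|$ counts its blocks. Two polymers are \emph{compatible} if their union is disconnected.

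For a finite union of blocks $V$, let $V_j$ be the set of sites at distance more than $jr'$ from $V^c$. Let $\partial V$ be the set of blocks outside $V$ adjacent to $V$, and let $\cE_V=\{\eta\cap\partial V=\emptyset\}$. The \emph{outside data} of $V$ consist of $x|_{V^c}$, the marks which do not meet $V$, the values $a_z$ for $z\notin V_{20}$, and the set $P'\setminus V_{30}$ with its values $s_z$. On $\cE_V$ they determine $\eta\setminus V$.

We call the following the \emph{reference rule} over $x'$. Sample $y$ as in Lemma~\ref{lem:secret}(ii). Independently in each cell, choose a regular set of positions $A$ with probability $\lambda_n^{|A|}/Z$, where $Z$ normalizes. Label the particles by the records of $y$.

\begin{lemma}\label{lem:factor}
There are weights $\rho(\gamma,x';\zeta)$, depending only on $x'|_\gamma$ and $(U_X)_{X\subset\gamma}$, with the following property. Given $\cE_V$ and the outside data, the law of $x'$ and the components $\gamma$ of $\eta\cap V$ is proportional to
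\[ W_{n+1}(x')\prod_\gamma\rho(\gamma,x';\zeta^\circ), \]
where $x'$ is uncrowded and fixed outside $V_{30}$, and the polymers $\gamma\subset V$ are pairwise compatible. Given these as well, the interior variables of the polymers (defined below) are independent, with laws depending only on $\gamma$ and $x'|_\gamma$, and all remaining variables follow the reference rule.
\end{lemma}
\begin{proof}
By the DLR equations, the conditional law is proportional to \eqref{eq:joint}. We describe an outcome by $y$, the positions, the set of bad cells, the labels in bad cells, and the marks. All other labels are records of $y$. The bad cells and marks of a component $\gamma$ lie in $\gamma_{100}$. The \emph{interior variables} $\omega_\gamma$ are the marks, positions, bad cells and labels of bad cells in $\gamma$, together with $a_z$ for $z\in P'\cap\gamma_{70}$ and $s_z$ for $z\in P'\cap\gamma_{60}$.

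A description corresponds to an outcome with the given components exactly when:
\begin{enumerate}[(a)]
\item the bad cells and marks in each $\gamma$ generate $\gamma$, the cells declared bad are bad relative to $y$, and all other cells are regular;
\item $x$ is uncrowded (if $n>n_0$) and decodes to $y$;
\item the records in the cells not declared bad are valid.
\end{enumerate}
Crowding can occur only at a bad cell, and decoding at $z$ automatically returns $y$ unless a bad cell is within distance $8r'$. For $z\in P'\cap V_{20}$ outside all the sets $\gamma_{70}$, the part of (c) which concerns the check registers of $z$ says that $z$ is solved. Apart from these conditions, and regularity outside the polymers, every condition therefore involves only $x'|_\gamma$ and $\omega_\gamma$ for a single $\gamma$. Call $\omega_\gamma$ \emph{consistent} if it satisfies them.

At distance more than $4r$ from the bad cells, all particles are happy and exactly the tolls of $P'$ are paid. So, up to a constant,
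\[ \prod_pw_n(x,p)=2^{-K|P'\cap V_{30}|}\prod_\gamma2^{t_\gamma-\beta_nu_\gamma}. \]
Here $u_\gamma$ is the number of unhappy particles in $\gamma$, and $t_\gamma$ is the number of unpaid tolls of $P'$ in $\gamma$, minus the number of tolls paid there for sites outside $P'$.

Now sum over the non-interior variables: first the $a_z$, then the $s_z$, then the positions. These give factors $2^{K_1}w_{n+1}(x',z)$, $2^{K_2}$ and $Z$, by Lemma~\ref{lem:secret}(i). Using \eqref{eq:K}, we obtain the lemma with
\begin{equation}\label{eq:rho}
\rho(\gamma,x')=\sum_{\omega_\gamma\text{ consistent}}
\frac{2^{t_\gamma-\beta_nu_\gamma}\prod_{X\text{ marked}}(e^{U_X}-1)\prod_{c\subset\gamma}\big(\lambda_n^{|P(x)\cap c|}/Z\big)}
{2^{K_2|P'\cap\gamma_{60}|}\prod_{z\in P'\cap\gamma_{70}}2^{K_1}w_{n+1}(x',z)}.
\end{equation}
This formula defines $\rho$ for complex $\zeta$ as well.
\end{proof}

\subsection{Estimates on the polymer weights}

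For a family of polymer weights put
\[ |\rho|=\sup_Q\sum_{\gamma\supset Q}e^{50|\gamma|}\|\rho(\gamma)\|_\infty, \]
where $Q$ ranges over blocks. We use two standard bounds.

First, consider objects $o$ with weights $\phi(o)\ge0$ and supports $\bar o$, which are finite non-empty sets of blocks. Call a set of objects \emph{linked} if the intersection graph of their supports is connected. If $\delta=\sup_Q\sum_{\bar o\ni Q}\phi(o)2^{|\bar o|}\le1$, then for every block $Q$ and $j\ge1$,
\begin{equation}\label{eq:tree}
\sum_{\substack{\mathcal A\text{ linked, covering }Q\\ j\le|\mathcal A|<\infty}}\ \prod_{o\in\mathcal A}\phi(o)\le\delta^j.
\end{equation}
Indeed, removing an object $o$ which covers $Q$ leaves linked sets which cover distinct blocks of $\bar o$. Induction on the maximal size of $\mathcal A$ then bounds the sum for $j=1$ by $1$. Applying this to $\phi/\delta$ gives \eqref{eq:tree}.

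Second, let $\Xi_V$ be the sum of $\prod\rho(\gamma)$ over compatible families in $V$. The Koteck\'y--Preiss theorem \cite{KP}, in the form \cite[Theorem~5.4]{FV} applied to the weights $e^{|\gamma|}\|\rho(\gamma)\|_\infty$ with size function $9|\gamma|$, gives the following. If $|\rho|\le1$, then
\begin{equation}\label{eq:cluster}
\Xi_V=\exp\sum_{Y\subset V}\cL_Y(\rho),
\end{equation}
where $Y$ ranges over polymers and $\cL_Y$ is the sum of the terms of the cluster expansion whose polymers have union $Y$. Moreover $\|\cL(\rho)\|\le1$, even if every term is replaced by its supremum norm. Hence
\begin{equation}\label{eq:lip}
\|\cL(\rho+\rho')-\cL(\rho)\|\le2|\rho'|\qquad\text{if }|\rho|,|\rho'|\le\tfrac12,
\end{equation}
because each term of the difference contains a factor $\rho'$, and $\rho'$ can be multiplied by $1/(2|\rho'|)$ without leaving the range of the bound.

\begin{lemma}\label{lem:estimate}
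We have $\rho=\rho_0+\rho_1+\rho_2$, where $\rho_0$ does not depend on $x'$, $\rho_1$ depends on $x'$ only through $P'$, and
\[ |\rho_0|\le e^{-2n^4+O(n^3)},\qquad|\rho_1|\le e^{-3n^4+O(n^3)},\qquad|\rho_2|\le e^{-4n^4+O(n^3)}. \]
In particular $|\rho|\le e^{-n^4}$.
\end{lemma}
\begin{proof}
Each consistent $\omega_\gamma$ extends by the reference rule to a configuration with no further bad cells, so Section~\ref{sec:decode} applies. We claim that the terms of \eqref{eq:rho} with a given set of faults $\cF$ and a given set of marks $\cX$ have total absolute value at most
\begin{equation}\label{eq:faults}
e^{-n^5|\cF|/4}\prod_{X\in\cX}2\|U_X\|_\infty.
\end{equation}
The unsafe sites lie in $O(|\cF|/T)$ blocks. A safe $z\in P'$ is solved, so its sum over $a_z$ is cancelled by the denominator, as are the sums over the $s_z$. For an unsafe $z$ we allow every value of $a_z$, and allow all its tolls to be unpaid. We also allow all labels at the grid points of Lemma~\ref{lem:determine}. Together these cost a factor $\exp(2^{o(n^3)}|\cF|/T)\le2^{|\cF|}$. By Lemma~\ref{lem:safe}(iii), safe points have $O(n^6u_\gamma)$ unpaid tolls in total.

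By Lemma~\ref{lem:determine}, it remains to sum over the positions and over the unhappy particles and their labels. Each unhappy particle contributes at most $\epsilon=2^{b_n-\beta_n+O(n^6)}$, and the sum is bounded by a product over cells. A cell outside $\cF$ contributes at most $1$. If each site is occupied independently with odds $\lambda_n$, a cell is irregular with probability at most $2e^{-n^5/2}$. In particular $Z\ge\frac12(1+\lambda_n)^{r^2}$. So a fault contributes at most $4e^{-n^5/2}+2(e^{2n^5\epsilon}-1)$, and \eqref{eq:faults} follows.

Regard faults and marks as objects, and let $\bar o$ be the set of blocks within distance $200r'$ of $o$. A connected set $X$ is traversed by a walk through at most $2|X|$ cells, so $|\bar X|=O(1+|X|/L)$. Hence
\begin{equation}\label{eq:barX}
e^{52|\bar X|}=O(e^{|X|/2}).
\end{equation}
Every bad cell is within $20r'$ of a fault. So the objects of a term are linked and their supports cover $\gamma$. For given objects there are thus at most $\prod2^{|\bar o|}$ choices of $\gamma$. Give each object its factor in \eqref{eq:faults}, multiplied by $e^{51|\bar o|}$. In \eqref{eq:tree} we then have $\delta=O(L^2e^{-2n^4})$.

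Let $\rho_2$ collect the terms with at least two objects, those with a single fault, and those with a single mark of size $|X|>n^5$. By \eqref{eq:tree} and \eqref{eq:barX}, $|\rho_2|\le\delta^2+O(L^2e^{-n^5/4})$.

The other terms have one mark $X$, with $|X|\le n^5$, and no fault, hence no bad cell. For each such $X$ they add up to an expectation under the reference rule, namely
\[ \E_{\rm ref}\big[e^{U_X}-1\big]=\E_{\rm ref}\big[e^{U^{\rm p}_X}-1\big]+\E_{\rm ref}\big[e^{U_X}-e^{U^{\rm p}_X}\big]. \]
Put the first summand in $\rho_0$ and the second in $\rho_1$. The first does not depend on $x'$, since the reference positions do not. Only $O(n^{11})<m/3$ registers of points of $P'$ have domains meeting $X$, so by Lemma~\ref{lem:secret}(ii) the second depends only on $P'$. Finally, \eqref{eq:barX} gives $|\rho_0|=O(L^2\|U^{\rm p}\|)$ and $|\rho_1|=O(L^2\|U^\ell\|)$.
\end{proof}

\subsection{Passing to infinite volume}

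We have assumed nothing about the Gibbs measure, so we must exclude defects which are imposed from infinity.

\begin{lemma}\label{lem:finite}
Almost surely all components of $\eta$ are finite.
\end{lemma}
\begin{proof}
Let $\epsilon>0$ be small, depending on $n$. Suppose that a block $Q$ lies in an infinite component, and let $V^{(j)}$ be its component in $\eta\cap Q^j$. Then $\eta\cap\partial V^{(j)}\subset V^{(j+1)}\setminus V^{(j)}$. As $|V^{(j)}|$ grows at most polynomially, $|\eta\cap\partial V^{(j)}|\le\epsilon|V^{(j)}|$ for infinitely many $j$. There are at most $(8e)^s2^{8s}\le e^{9s}$ pairs $(V,C)$ with $V\supset Q$ connected, $|V|=s$ and $C\subset\partial V$. By Borel--Cantelli, it suffices to show that the event $A=\{V\subset\eta,\ \eta\cap\partial V=C\}$ has probability at most $2e^{-10s}$ whenever $|C|\le\epsilon s$.

Let $M$ be the sum of $|\bar X|$ over the marks which meet $C^{130}$. Given $x$, marks are independent and have probabilities at most $\|U_X\|_\infty$. By \eqref{eq:barX}, $\E e^{50M}\le e^s$, so $\P(M\ge s/4)\le e^{-11s}$.

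On $A\cap\{M<s/4\}$, apply Lemma~\ref{lem:repair} and erase the marks which meet $C^{130}$. This removes $C$ from $\eta$, adds nothing to $\eta$, and removes at most $O(|C|)+s/4\le s/2$ blocks of $V$. So the result lies in $A'=\cE_V\cap\{|\eta\cap V|\ge s/2\}$. Condition on $x$ outside $C^{130}$ and on the marks which avoid $C^{130}$. Every allowed filling with no further marks then has probability at least $e^{-\kappa|C|}$, where $\kappa$ depends only on $n$. Taking $\epsilon\le1/\kappa$, we get $\P(A,\,M<s/4)\le e^s\P(A')$. By Lemma~\ref{lem:factor} and $\Xi_V\ge1$,
\[ \P(A')\le e^{-25s}\prod_{\gamma\subset V}\big(1+e^{50|\gamma|}\|\rho(\gamma)\|_\infty\big)\le e^{-24s}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:RG}]
Define
\[ U'^{\rm p}=\cL(\rho_0+\rho_1)-\cL(\rho_0),\qquad U'^\ell=\cL(\rho)-\cL(\rho_0+\rho_1),\qquad h=\Delta\cL(\rho_0). \]
The term indexed by $Y$ involves only the $U_X$ with $X\subset Y$, so it does not depend on $\zeta_0$ unless $0\in Y$. By Lemma~\ref{lem:estimate} and \eqref{eq:lip}, $U'=U'^{\rm p}+U'^\ell$ is a small $(n+1)$-perturbation and $|h|\le4e^{-n^4}$.

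Take a large square $\Lambda$ made of blocks. Remove from it every component of $\eta$ which is not contained in $\Lambda$, together with all adjacent blocks, and call the remainder $\mathbf V$. The event $\{\mathbf V=V\}$ is the intersection of $\cE_V$ with an event determined by $\eta\setminus V$. So Lemma~\ref{lem:factor} applies conditionally on it. By Lemma~\ref{lem:finite}, $\mathbf V$ almost surely exhausts $\Z^2$ as $\Lambda$ grows.

Given $\mathbf V$ and its outside data, $x'$ has law proportional to $W_{n+1}\Xi_{\mathbf V}$. By \eqref{eq:cluster}, the resulting conditional law on a fixed finite set, given the rest of $x'$, converges to the one prescribed by $U'(\zeta^\circ)$. By bounded convergence, $x'$ is Gibbs for $U'(\zeta^\circ)$.

Finally, let
\[ I=\prod_{X\ni0\text{ marked}}\frac{e^{U_X(x;\zeta)}-1}{e^{U_X(x;\zeta^\circ)}-1}. \]
Then $\E[I\mid x]=e^{\Delta U(x;\zeta)}$. On the other hand, if $0\in\mathbf V$, then by \eqref{eq:rho} the expectation of $I$ given $\mathbf V$, its outside data and $x'$ is $\Xi_{\mathbf V}(x';\zeta)/\Xi_{\mathbf V}(x';\zeta^\circ)$. This ratio converges boundedly to $e^{h(\zeta)+\Delta U'(x';\zeta)}$. Taking expectations completes the proof.
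\end{proof}

\section{The nearest-neighbor model}\label{sec:nn}

In this section $n=n_0$. Let $A=\{0,1\}^{b_n}\cup\{\text{vacant}\}$. Then $W_n(x)=\prod_v\hat w\big((x_{v+e})_{e\in B(0,3r)}\big)$ for a strictly positive function $\hat w$ on $A^{B(0,3r)}$. We realize this weight exactly by a nearest-neighbor one.

For $e\in B(0,3r)$, fix a shortest lattice path from $e$ to $0$, of length $l_e$. For each site $v$, place $A$-valued variables $g^{v,e}_1,\dots,g^{v,e}_{l_e}$ along the translate of this path by $v$, and put $g^{v,e}_0=x_{v+e}$. The spin $\sigma_u$ consists of $x_u$ and all the variables placed at $u$, so it ranges over a finite set $S$. Let $\Pi$ be a stochastic matrix on $A$ with positive entries, so close to the identity that $\tilde w=(\bigotimes_e\Pi^{l_e})^{-1}\hat w$ is strictly positive. The weight
\[ \prod_v\Big[\tilde w\big((g^{v,e}_{l_e})_e\big)\prod_e\prod_{i=1}^{l_e}\Pi\big(g^{v,e}_{i-1},g^{v,e}_i\big)\Big] \]
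is a product of positive one-site and nearest-neighbor factors, so it comes from a nearest-neighbor interaction $\Phi^*$. Summing the $v$-th bracket over $g^v=(g^{v,e}_i)_{e,\,i\ge1}$ gives the $v$-th factor of $W_n(x)$.

\begin{prop}\label{prop:unique}
Some neighborhood $\cO$ of $\Phi^*$ is free of phase transitions. For $\Phi\in\cO$, the $x$-marginal of $\mu_\Phi$ is Gibbs for a small perturbation which is invariant under $r\Z^2$.
\end{prop}
\begin{proof}
Let $\zeta_1,\dots,\zeta_k$ be the coordinates of $\Phi-\Phi^*$, and let $f$ be a real local function. Assign the term of $\Phi-\Phi^*$ on each edge to the union of the cells containing its endpoints. Assign $\zeta_0f$ to a connected union of cells containing $0$ and the support of $f$. This gives a family $\Psi=(\Psi_X)$ of functions of $\sigma$. Make its terms positive by adding constants, and mark sets as in Section~\ref{sec:RG}, starting from any Gibbs measure $\mu$ for $\Phi$.

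Let $\eta$ now be the set of cells within distance $20r$ of a mark, and use cells in place of blocks. The outside data of $V$ are $\sigma|_{V^c}$, the marks avoiding $V$, the $g^v$ with $v$ within $4r$ of $V^c$, and $x$ within $8r$ of $V^c$. Under $\Phi^*$ the $g^v$ are independent given $x$, and the law of $g^v$ depends only on $x|_{B(v,3r)}$. So the conclusion of Lemma~\ref{lem:factor} holds with $(\sigma,x,W_n)$ in place of $(x,x',W_{n+1})$, and with
\[ \rho(\gamma,x)=\sum_{\cX\text{ generating }\gamma}\E_{\Phi^*}\Big[\prod_{X\in\cX}(e^{\Psi_X}-1)\ \Big|\ x\Big]. \]
If the polydisc is small enough, then \eqref{eq:tree} shows that $|\rho|\le\frac12e^{-3n^4}$. It also shows that the components of $\eta$ are finite, since the marks are dominated by independent ones. Only the radius for $\zeta_0$ has to depend on $f$. The last three paragraphs of the proof of Proposition~\ref{prop:RG} use nothing else. They show that $x$ is Gibbs for $U_{n_0}(\zeta^\circ)$, where $U_{n_0}=\cL(\rho)$ is small, and that $\mu(e^{\zeta_0f})=\E e^{\Delta U_{n_0}(x;\zeta)}$. Taking $f=0$ gives the second assertion.

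Now iterate Proposition~\ref{prop:RG}, obtaining $U_j$ and $h_j$ for $j\ge n_0$. Since $|\Delta U_j|\le2\|U_j\|\to0$,
\[ \log\mu(e^{\zeta_0f})=\sum_{j\ge n_0}h_j(\zeta)\qquad\text{for all real }\zeta\in\cD. \]
The right-hand side is holomorphic on $\cD$ and does not depend on the choice of $\mu$. Differentiating at $\zeta_0=0$ shows that $\mu(f)$ is the same for all Gibbs measures, and is analytic in $\Phi$. When the Gibbs measure is unique, the pressure is differentiable and its partial derivatives are expectations of local functions \cite[Chapter~16]{Georgii}. So the pressure is analytic too.
\end{proof}

\section{Coding results}\label{sec:coding}

Fix $\Phi\in\cO$ and let $\sigma$ have law $\mu_\Phi$. A \emph{tower} is a sequence $(x_n)_{n\ge n_0}$ with $x_{n+1}=D(x_n)$. The $x$-component of $\sigma$ generates a random tower, and each of its levels is translation-invariant. We use the perturbations $U_n$ obtained with $f=0$, so the polymer weights at level $n$ are invariant under $r_{n+1}\Z^2$. Below they are evaluated at the real parameter corresponding to $\Phi$, where they are non-negative.

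\subsection{Sampling one level from the next}

We sample the polymers by the loss network of Fern\'andez, Ferrari and Garcia~\cite{FFG}. Copies of each polymer $\gamma$ are born at the times of a Poisson process on $\R$ of rate $\|\rho(\gamma)\|_\infty$. Each copy has an independent exponential lifetime of mean one, and an independent uniform variable in $[0,1]$. Its \emph{parents} are the incompatible copies alive at its birth. Given $x'$, a copy is \emph{kept} if none of its parents is kept and its uniform variable is at most $\rho(\gamma,x')/\|\rho(\gamma)\|_\infty$.

For a block $Q$, let $\cK(Q)$ be the union of the copies alive at time $0$ which meet $Q^{20}$, and of all their ancestors. This set does not depend on $x'$. Call $Q$ \emph{quiet} if $\cK(Q)=\emptyset$. Summing over chains of parents, each generation contributes a factor at most $9|\rho|$. So there are finitely many ancestors, the rule for keeping copies is well defined, and
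\begin{equation}\label{eq:clan}
\P(Q\text{ is not quiet})\le\E|\cK(Q)|=O(e^{-n^4}).
\end{equation}

Take the kept copies alive at time $0$ as the polymers. Then sample their interior variables and the remaining variables as in Lemma~\ref{lem:factor}, using separate independent randomness for each polymer, each site and each cell. This defines a configuration $F_n(x',\xi_n)$, where $\xi_n$ denotes all the randomness used. We may view $\xi_n$ as an \iid\ process on $r'\Z^2$, and take $F_n$ to commute with $r'\Z^2$.

If only polymers in a finite set $V$ are used, the kept copies form a birth-and-death chain which is reversible for the polymer gas in $V$. Letting $\mathbf V$ exhaust $\Z^2$, as in the proof of Proposition~\ref{prop:RG}, we see that $F_n(x',\xi_n)$ has the conditional law of $x_n$ given $x_{n+1}=x'$. So for every $N$ we may realize the tower by sampling $x_N$ and setting
\begin{equation}\label{eq:sampler}
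x_n=F_n(x_{n+1},\xi_n),\qquad n_0\le n<N,
\end{equation}
with independent $\xi_n$. In the same way, the polymers of Section~\ref{sec:nn} give $\sigma=F(x_{n_0},\xi)$.

The restriction of $F_n(x',\xi_n)$ to $Q$ depends on $x'$ only through $Q^{20}\cup\cK(Q)$. If $Q$ is quiet, then there is no bad cell in $Q^{20}$, and the positions in $Q$ do not depend on $x'$.

\subsection{The sparse version is a factor of an \iid\ process}

\begin{prop}\label{prop:fiid}
In the sparse version, $\sigma$ is a factor of an \iid\ process.
\end{prop}
\begin{proof}
Run \eqref{eq:sampler} twice with the same randomness, starting once from $x_N$ and once from the empty configuration. Let $\sigma$ and $\tilde\sigma$ be the resulting spin fields. Everything is invariant under $r_N\Z^2$. Let $d_n$ be the probability that the two runs differ in an $n$-cell at level $n$, averaged over a period. Define $p_n$ in the same way for differences in positions.

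Consider the event that a block $Q$ is not quiet and that the two runs differ at level $n+1$ somewhere in $Q^{20}\cup\cK(Q)$. Since $\xi_n$ is independent of level $n+1$, its averaged probability is $O(e^{-n^4})\,d_{n+1}$ by \eqref{eq:clan}. Off this event the positions in $Q$ agree.

Suppose next that $Q$ is quiet and that the positions at level $n+1$ agree on $Q^{20}$. A cell of $Q$ can then differ only if it meets the domain of a bit register, of a check register, or of a symbol register which is non-zero in one of the runs. For any polynomial $f_z$, at most a fraction $\theta$ of the symbols are non-zero. The bit and check registers of a point have total area $O(r'^2/q^3)$. So such cells form a fraction $O(n^62^{-n})$ of $Q$. No cell differs unless level $n+1$ differs in $Q^{20}$. Altogether,
\[ p_n\le2^{-n/2}d_{n+1},\qquad d_n\le41^2p_{n+1}+2^{-n/2}d_{n+1}. \]
Hence $d_n\le\frac12\max(d_{n+1},d_{n+2})$ for $n\le N-2$, and $d_{n_0}\to0$ as $N\to\infty$. The map $F$ multiplies the density of differences by at most a constant. So $\sigma$ and $\tilde\sigma$ differ on a set of arbitrarily small density.

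The field $\tilde\sigma$ is a factor of an \iid\ process only with respect to $r_N\Z^2$, and it remains to remove this periodicity. Given $\epsilon>0$, choose $N$ large and approximate the factor map by one of finite range. This gives a finitely dependent field $\hat\sigma$, coupled $r_N\Z^2$-invariantly with $\sigma$, which differs from it with density at most $\epsilon$. Take any family of squares whose common side is a multiple of $r_N$, and whose distances exceed the range of dependence. The restrictions of $\hat\sigma$ to the squares are independent, and on each square the expected fraction of differences from $\sigma$ is at most $\epsilon$. So $\sigma$ can be coupled with independent copies of its own marginal on a square, with an expected fraction at most $2\epsilon$ of differences on each square.

By Rokhlin's lemma there is such a family which is a factor of an \iid\ process and covers a fraction at least $1-\epsilon$ of the plane. Fill its squares with independent copies of the marginal, and the rest with a fixed spin. The result is a factor of an \iid\ process. Averaging the couplings over translations shows that its $\bar d$-distance from $\sigma$ is at most $3\epsilon$. Since factors of \iid\ processes form a $\bar d$-closed class, we are done.
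\end{proof}

\subsection{Differences spread downwards}

We first describe the cells below which errors are rare on every scale. In a tower, declare every $n_0$-cell \emph{solid}. An $(n+1)$-cell $Q$ is solid if $x_n$ has no bad cell in $Q^{20}$, and at most a fraction $\delta_n=2^{-2n^2}$ of the $n$-cells in $Q$ are not solid.

\begin{lemma}\label{lem:solid}
In the random tower, an $n$-cell is solid with probability at least $1-\delta_n/2$.
\end{lemma}
\begin{proof}
Realize the tower by \eqref{eq:sampler}, and strengthen the definition by requiring $Q$ to be quiet. We prove the bound for this notion, by induction on $n$. Solidity of an $n$-cell is now a function of those copies of polymers, at levels $j<n$, which are alive at time $0$ and come within $20r_n$ of the cell. These copies form a Poisson process.

Take two $n$-cells at distance more than $100r_n$. The covariance of their indicators is at most the expected number of copies relevant to both. At level $j$, such a copy has at least $t=r_n/r_{j+1}$ blocks and contains one of $O(t^2)$ given blocks. So the expected number is $O(t^2e^{-t}e^{-j^4})$. As $t\ge2^{n^3}$ for $j<n-1$, the sum over $j$ is $O(e^{-(n-1)^4})$.

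The fraction of non-solid $n$-cells in $Q$ therefore has variance $O(L^{-2})$, and its mean is at most $\delta_n/2$. By Chebyshev's inequality and \eqref{eq:clan}, $Q$ fails to be solid with probability $O(L^{-2}\delta_n^{-2}+e^{-n^4})\le\delta_{n+1}/2$.
\end{proof}

The \emph{leader} of an $n$-cell is the position and label of the lexicographically first particle of $x_n$ in it. An empty cell has a dummy leader, with a dummy position. Let $k_n=2^{n^2}$ in the sparse version and $k_n=2$ in the dense version. Given a collection of towers, call an $n$-cell \emph{diverse} if there are $k_n$ towers in the collection in which the cell is solid and has pairwise distinct leaders.

\begin{lemma}\label{lem:diverse}
If an $N$-cell is diverse, then at least $99\%$ of its $n_0$-cells are diverse.
\end{lemma}
\begin{proof}
As $n_0$ is large, it suffices to show that in a diverse $(n+1)$-cell $Q$, all but a fraction $O(2^{-n})$ of the $n$-cells are diverse. Fix $k=k_{n+1}$ towers which witness that $Q$ is diverse. All but a fraction $k\delta_n=O(2^{-n})$ of the cells $c\subset Q$ are solid in all of them. In each tower, the leader of each such $c$ is a right particle, so it determines $P(x_{n+1})\cap Q$. Group the towers by the position of the leader of $Q$. Towers in different groups then have different leaders in every $c$.

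Consider a group of size $s\ge2$, with leader at $z$. The point $z$ is solved in each tower, and its labels are distinct. So its symbols come from distinct polynomials $f_1,\dots,f_s$ of degree $O(n^{32})$. The symbol strips of $z$ cover $Q$. If $c$ lies inside one of them, then towers with different symbols on this strip have different leaders in $c$. Only a fraction $O(q^3/L)$ of the cells lie in no single strip.

For a uniform index $(t_0,t_1,t_2)$, the values $f_i(t_0)$ are distinct and $t_1\ne0$, except with probability $O(k^2n^{32}/q)=O(2^{-n})$. In that case the values $t_1f_i(t_0)+t_2$ are distinct. This settles the dense version, in which $\pi$ is the identity.

In the sparse version, fix $t_0$ for which the $f_i(t_0)$ are distinct. As functions of $(t_1,t_2)$, the values $t_1f_i(t_0)+t_2$ are uniform and pairwise independent. If $s>2^{2n}$, then by Chebyshev's inequality at least $\theta s/2\ge2^{-2n}s$ of them lie in $\Sigma$, except with probability $4/(\theta s)=O(2^{-n})$. So a group of size $s$ has at least $2^{-2n}s$ distinct leaders in $c$, for all but a fraction $O(2^{-n})$ of the cells. For $s\le2^{2n}$ the same statement is trivial. By Markov's inequality, for all but a fraction $O(2^{-n})$ of the cells, the groups with this property contain at least half of the towers. Such a cell has at least $2^{-2n}k_{n+1}/2=k_n$ distinct leaders.
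\end{proof}

\subsection{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}

Let $Q$ be an $N$-cell, with $N\to\infty$, and let $u$ be the position of its leader in the random tower. By invariance, a given site is a particle of $x_N$ with probability at most $4N^6/r_N^2$. An empty cell is bad, so by \eqref{eq:clan} the cell $Q$ is empty with probability $O(e^{-N^4})$. Thus
\begin{equation}\label{eq:spread}
\max_v\P(u=v)\le2^{-N^4}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Use the sparse version. By Propositions~\ref{prop:unique} and~\ref{prop:fiid}, it remains to show that $\sigma$ is not ffiid. Suppose that it is. For an $n_0$-cell $c$, let $\hat x(c)$ be its leader if all coding radii in $c$ are at most $R$, and let $\hat x(c)=\star$ otherwise. Fix $R$ so that $\P(\hat x(c)=\star)\le0.01$. The field $\hat x$ is finitely dependent. So for large $N$, its restrictions to the left quarter $Q_1$ and the right quarter $Q_2$ of $Q$ are independent.

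For $i=1,2$, define a list $\Lambda_i$ from $\hat x|_{Q_i}$. If more than half of the cells of $Q_i$ have a star, let $\Lambda_i=\emptyset$. Otherwise, consider all towers in which $Q$ is solid and whose leaders agree with $\hat x$ on the unstarred cells of $Q_i$. Let $\Lambda_i$ be the set of positions of the leader of $Q$ in these towers.

For this collection of towers, no unstarred cell of $Q_i$ is diverse, and these cells make up at least an eighth of $Q$. By Lemma~\ref{lem:diverse}, $Q$ is not diverse. Hence $|\Lambda_i|<k$, where $k=k_N=2^{N^2}$. On the other hand, Lemma~\ref{lem:solid} and Markov's inequality give
\[ \P(u\in\Lambda_1\cap\Lambda_2)\ge0.9. \]
Call $v$ heavy if $\P(v\in\Lambda_1)>1/(10k)$. There are at most $10k^2$ heavy values, so by \eqref{eq:spread} the probability that $u$ is heavy tends to zero. By independence, the probability that $\Lambda_1\cap\Lambda_2$ contains a value which is not heavy is at most $\E|\Lambda_2|/(10k)\le0.1$. This is a contradiction.
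\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Use the dense version. By Proposition~\ref{prop:unique}, it remains to show that $\sigma$ is not a factor of an \iid\ process $Y$. Suppose that it is. Then there is a finite-range factor $\hat x$ of $Y$ which differs from $x_{n_0}$ on a given $n_0$-cell with probability at most $10^{-4}$. Let $d$ denote the fraction of $n_0$-cells of $Q$ on which two configurations differ. The event $A$ that $Q$ is solid and $d(x_{n_0},\hat x)\le0.01$ has probability at least $0.98$. By Lemma~\ref{lem:diverse}, two outcomes in $A$ with different values of $u$ give fields $\hat x$ at distance at least $0.9$.

Since $u$ takes at most $r_N^2+1$ values, there is $v$ with $\P(A,\,u=v)\ge r_N^{-2}/2$. Let $\psi$ be the $d$-distance from $\hat x$ to the set of values which $\hat x|_Q$ takes on this event. Then $\P(\psi=0)\ge r_N^{-2}/2$, while $\P(\psi\ge0.9)\ge0.9$ by \eqref{eq:spread}. But $\psi$ is a function of $O(r_N^2)$ independent variables, each of which changes it by $O(r_N^{-2})$. The bounded differences inequality~\cite{McD} gives $\P(|\psi-\E\psi|\ge0.45)\le2e^{-cr_N^2}$, with $c>0$ independent of $N$. One of the two preceding events is contained in this one, which is a contradiction for large $N$.
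\end{proof}

\section{Open questions}\label{sec:open}

Our models are not monotone, so they leave open the question in \cite[Section~6.2]{RS} about local functions of monotone models. Their spin sets are also enormous, and it would be interesting to know which structural assumptions exclude this behavior.

\begin{question}
Is a unique Gibbs measure of a reflection-positive nearest-neighbor interaction always ffiid?
\end{question}

In our examples the coding type is locally constant in the interaction.

\begin{question}
Can a connected open set which is free of phase transitions contain both an interaction whose Gibbs measure is ffiid and one whose Gibbs measure is not?
\end{question}

\end{document}
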